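\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{obs}{Remark}[section]

\title{Closed Hyperbolic Manifolds Have No Continuous Geodesic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of any dimension $n\geq 2$. We prove
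that $M$ has no continuous foliation by geodesics. This was known for even $n$,
by the Euler characteristic, and for $n=3$, by a theorem of Zeghib from 1993.
As a consequence, $M$ has no nontrivial continuous totally geodesic foliation.
The proof uses the linking of stable and unstable sets to bound their Hausdorff
measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\HH^n$ be a closed connected hyperbolic manifold. We ask
whether $M$ can be foliated by geodesics when no regularity beyond continuity
is required. Once its leaves are oriented, such a foliation is a continuous
section of the unit tangent bundle whose image is invariant under the geodesic
flow. So the question is a case of the problem of describing the invariant
topological submanifolds of an Anosov system, which goes back to Smale and
Hirsch (see \cite{Hi}, \cite{Ba}).

In zero and positive curvature the standard examples are the linear foliations
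of tori and the Hopf fibrations. The space $\HH^n$ also has many foliations by
geodesics. If $n$ is even, none of them descends to $M$, because
$\chi(M)\neq0$. If $n$ is odd this obstruction disappears. Moreover, the coarse
version of the question can have a positive answer, since fibered hyperbolic
$3$-manifolds are foliated by quasigeodesics (\cite{CT}, \cite{Z2}).

The closest earlier work is that of Zeghib. His rigidity theorems for
differentiable and rectifiable invariant sets (\cite{Z3}, \cite{Z4}) exclude
differentiable foliations in every dimension. In \cite{Z2} he excluded
continuous foliations when $n=3$. Totally geodesic leaves of dimension at least
two are much more rigid and are well understood (\cite{Z1}, \cite{Ra},
\cite{Sh}). To our knowledge, the case of continuous foliations by geodesics
has remained open in every odd dimension $n\geq5$.

Dimension three is special for the following reason. The flow along the leaves
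is expansive, and on a $3$-manifold the stable and unstable sets of an
expansive flow form two singular foliations (\cite{IM}, \cite{Pa}, after
\cite{H}, \cite{L}). No such description exists when the transverse dimension
is larger than two. Already for expansive homeomorphisms of $3$-manifolds,
local stable and unstable sets need not have complementary dimensions
(\cite{FR}) and need not be locally connected (\cite{A}). See \cite{Po} for a
survey.

Our starting point is an idea of Artigue, Brum and Potrie
(\cite[Proposition 3.1]{ABP}), who build on work of Vieitez (\cite{V}). At a
topologically hyperbolic periodic point the stable and unstable sets are
homologically linked. Away from the point they stay apart, a property that is
called ``big angles'' in \cite{ABP}. The linking therefore survives when the
point is moved, and it forces the stable set of one point to meet the unstable
set of a nearby one.

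We extend this idea in two directions. First, we obtain linked stable and
unstable sets from Poincar\'e duality, with no assumption on periodic orbits.
Second, we use the linking at exponentially small scales. If the frame carried
along an orbit segment of length $2T$ returns close to its initial position,
then the angles at the midpoint are big at scale $e^{-T}$. It follows that
essentially distinct segments of this kind have midpoints at distance at least
of order $e^{-T}$, so the volume of $M$ bounds their number. In this way we
find a piece of an unstable set which has topological dimension at least
$(n-1)/2$ and finite Hausdorff measure in dimension $(n-1)/2$. As in the
rigidity theorems for limit sets (\cite{Bo}, \cite{BK}), the coincidence of the
two dimensions produces something flat. The rigidity of unipotent flows then
gives a contradiction.

\subsection{Definitions and statement of results}

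\begin{defi}
A \emph{geodesic foliation} of dimension $k$ of a closed Riemannian manifold is
a continuous field of tangent $k$-planes such that every point lies on a
complete totally geodesic immersed $k$-manifold everywhere tangent to the
field.
\end{defi}

Every $C^0$ foliation with totally geodesic leaves is of this kind. Indeed, a
short geodesic segment in a plaque depends continuously on its endpoints, so
the tangent planes vary continuously. Our main result is the following.

\begin{teo}\label{main}
A closed hyperbolic manifold of dimension $n\geq2$ has no geodesic foliation of
dimension one.
\end{teo}

The proof is by contradiction. From now on, except in the two corollaries
below, we suppose that $M$ has such a foliation, and we put $m=n-1$. After
passing to a finite cover, $M$ is orientable and the foliation is tangent to a
continuous unit vector field. Its lift $X$ to $\HH^n$ is uniformly continuous.

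An oriented geodesic $\ell$ of $\HH^n$ is identified with its pair of endpoints
$(\ell^-,\ell^+)$ in the sphere $S^m$ at infinity. Let $P$ be the set of
oriented geodesics tangent to $X$, which we call \emph{leaves}. It is closed in
the space of oriented geodesics, and we shall see that it is a connected
topological $m$-manifold. The \emph{stable sets} are the fibers of the map
$\ell\mapsto\ell^+$ on $P$, and the \emph{unstable sets} are the fibers of
$\ell\mapsto\ell^-$.

Homology and cohomology have coefficients in $\Z_2=\Z/2\Z$, and $H^*_c$ is
sheaf cohomology with compact supports. Let $q^s$ be the least $j$ such that
$H^j_c(S)\neq0$ for some stable set $S$. Define $q^u$ in the same way with
unstable sets. Both numbers are finite (Remark \ref{finite}). We write $q=q^s$.

If $Y\subset P$ is open and $C$ is closed in $Y$, we put
\[
H^q_C(Y)=H^q(Y,Y\setminus C)=\operatorname{Hom}(H_q(Y,Y\setminus C),\Z_2).
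\]
An element of this group is a linear function on the singular $q$-chains of $Y$
whose boundary misses $C$. It vanishes on boundaries and on chains that miss
$C$.

\begin{defi}
An \emph{unstable cycle} is a class $\beta\in H^q_U(P)$, where $U$ is an
unstable set. Its \emph{support} $|\beta|$ is the closed subset of $U$ formed
by the points having no open neighborhood on which $\beta$ restricts to zero.
\end{defi}

One can picture $\beta$ as a locally finite cycle of dimension $m-q$ in $U$,
and $\beta(c)$ as its intersection number with $c$. In section \ref{linking} we
prove that these objects exist.

\begin{prop}\label{existence}
There is an unstable cycle with nonempty support. Moreover, $q^s\geq1$ and
$q^s+q^u\leq m$.
\end{prop}

So, after reversing $X$ if necessary, unstable cycles have dimension at least
$m/2$. Their recurrence is studied in section \ref{recurrence}. In section
\ref{size} we prove the following bound in the opposite direction, and we
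deduce Theorem \ref{main}.

\begin{prop}\label{measure}
There are an unstable cycle $\beta$ and an open set $V\subset P$ meeting
$|\beta|$ such that $\{\ell^+:\ell\in|\beta|\cap V\}\subset S^m$ has finite
$m/2$-dimensional Hausdorff measure.
\end{prop}

Theorem \ref{main} supplies the missing case of each of the next two
statements.

\begin{cor}
A closed hyperbolic $n$-manifold has no geodesic foliation of dimension $k$ for
any $0<k<n$.
\end{cor}

\begin{proof}
For $k=1$ this is Theorem \ref{main}. We recall the known argument for
$k\geq2$. By the theorem of Ratner and Shah (\cite{Sh}), the closure of the set
of tangent planes of a leaf consists of all the $k$-planes tangent to some
closed immersed totally geodesic submanifold. By continuity these planes belong
to the foliation. Hence that submanifold has dimension $k$, and the leaf is
compact. A compact leaf is determined by a finitely generated subgroup of
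$\Gamma$. So there are only countably many leaves, which is absurd.
\end{proof}

\begin{cor}
No closed locally symmetric manifold of negative curvature has a continuous
foliation by geodesics.
\end{cor}

\begin{proof}
Closed complex, quaternionic and Cayley hyperbolic manifolds have nonzero Euler
characteristic by Hirzebruch proportionality, so they have no line fields. The
real hyperbolic case is Theorem \ref{main}.
\end{proof}

\section{Linking properties}\label{linking}

Here we introduce coordinates on $P$, show that an unstable cycle is linked
with the stable set of each point of its support, and prove Proposition
\ref{existence}.

We use the model $\HH^n=\R^m\times(0,\infty)$, with base point $x_0=(0,1)$. The
open ball of radius $r$ about $0\in\R^m$ is $B_r$. Let $G\supset\Gamma$ be the
group of orientation preserving isometries, and let $\iota(x)=x/|x|^2$. For
$t\in\R$ and $v\in\R^m$ define $h_t,n_v\in G$ by
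\[
h_t(x)=e^tx,\qquad n_v(x)=\iota(\iota(x)+(v,0)).
\]
For $g\in G$ let $\ell_g$ be the geodesic from $g(0)$ to $g(\infty)$, and put
\[
\Omega=\{g\in G:\ell_g\in P\}.
\]
This set is closed. It is invariant under $\Gamma$ on the left and under $h_t$
on the right, and $\Gamma\backslash\Omega$ is compact.

Each $g\in\Omega$ gives coordinates $a_g,b_g\colon P\to\R^m\cup\{\infty\}$,
\[
a_g(\ell)=g^{-1}(\ell^-),\qquad b_g(\ell)=\iota(g^{-1}(\ell^+)),
\]
which vanish at $\ell_g$. We have
\begin{equation}\label{scaling}
a_{gh_t}=e^{-t}a_g,\quad b_{gh_t}=e^tb_g,\quad b_{gn_v}=b_g-v,\quad
h_tn_v=n_{e^{-t}v}h_t.
\end{equation}
Sets defined by conditions on $a_g$ and $b_g$ are understood to be subsets of
$P$. Since $P$ is closed in the space of geodesics, the set
$\{|a_g|\leq R,\ |b_g|\leq\eps\}$ is compact whenever $R\eps<1$.

The stable and unstable sets of $\ell_g$ are $S_g=\{b_g=0\}$ and
$U_g=\{a_g=0\}$. The other coordinate maps each of them homeomorphically onto a
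closed subset of $\R^m$:
\[
S'_g=a_g(S_g),\qquad U'_g=b_g(U_g)=\{v:gn_v\in\Omega\}.
\]
These subsets depend only on $\Gamma g$. They are upper semicontinuous, in the
sense that $\{(g,v):v\in S'_g\}$ and $\{(g,v):v\in U'_g\}$ are closed in
$\Omega\times\R^m$.

Let $\Sigma=\{x\in\HH^n:|x|=1\}$ and $Q_g=\{|a_g|<1,\ |b_g|<1\}$. A leaf $\ell$
belongs to $Q_g$ exactly when $g^{-1}\ell$ crosses the hyperplane $\Sigma$ from
inside to outside. In that case let $\kappa_g(\ell)\in B_1$ be the horizontal
coordinate of the crossing point. For $y\in B_1$ let $\sigma_g(y)$ be the leaf
through $g(y,\sqrt{1-|y|^2})$.

\begin{lema}\label{chart}
Let $g\in\Omega$.
\begin{enumerate}
\item The map $\kappa_g$ is a homeomorphism from $Q_g$ onto an open subset of
$B_1$, with inverse $\sigma_g$. This subset contains a ball $B_{\rho_0}$ with
$\rho_0>0$ independent of $g$.
\item We have $\kappa_g=a_g$ on $S_g\cap Q_g$ and $\kappa_g=b_g$ on
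$U_g\cap Q_g$.
\item $S'_g\cap U'_g\cap B_1=\{0\}$.
\end{enumerate}
\end{lema}

\begin{proof}
Both $\kappa_g$ and $\sigma_g$ are continuous. Since exactly one leaf passes
through each point, they are inverse bijections between $Q_g$ and the open set
$\sigma_g^{-1}(Q_g)$. The map $(g,y)\mapsto(a_g,b_g)(\sigma_g(y))$ is
continuous and $\Gamma$-invariant, and it vanishes for $y=0$. Compactness of
$\Gamma\backslash\Omega$ gives $\rho_0$.

If $\ell\in S_g$, then $g^{-1}\ell$ is the vertical line over $a_g(\ell)$. If
$\ell\in U_g$, then $\iota(g^{-1}\ell)$ is the vertical line over $b_g(\ell)$,
and $\iota$ fixes $\Sigma$ pointwise. This proves (2). Finally, if
$y\in S'_g\cap U'_g\cap B_1$, then by (2) the leaf $\sigma_g(y)$ has
coordinates $(y,0)$ and also $(0,y)$. So $y=0$.
\end{proof}

\begin{obs}\label{finite}
By the lemma $P$ is an $m$-manifold. It is connected, being a continuous image
of $\HH^n$. Hence $H^m_c(P)\neq0$. The Leray spectral sequence with compact
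supports of $\ell\mapsto\ell^\pm$ shows that some fiber has nonzero $H^*_c$. So
$q^s$ and $q^u$ are finite.
\end{obs}

For $g\in\Omega$ put
\[
Y_g(\eps)=\{|b_g|<\eps\},\qquad C_g(R,\eps)=Y_g(\eps)\cap\{|a_g|\leq R\}.
\]
For $R>0$, an \emph{$(R,\eps)$-chain for $g$} is a singular $q$-chain in
$\{|a_g|<2R,\ |b_g|<\eps\}$ whose boundary lies in $\{|a_g|>R\}$. By excision,
every class in $H_q(Y_g(\eps),Y_g(\eps)\setminus C_g(R,\eps))$ is represented
by such a chain. For small $\eps$ these chains will play the role of a stable
disc through $\ell_g$.

We need two standard facts about sheaves of $\Z_2$-vector spaces (see
\cite[Chapters II and III]{KS}). We write $\mathbf 1_C$ for the constant sheaf
on a closed set $C$, extended by zero. Thus
$H^q_C(Y)=\operatorname{Hom}(\mathbf 1_C,\mathbf 1_Y[q])$ in the derived
category.

\begin{itemize}
\item \emph{Base change.} Let $p\colon Y\to\R^m$ be continuous, with $Y$
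locally compact. The stalk of $R^jp_!\mathcal F$ at $v$ is
$H^j_c(p^{-1}(v);\mathcal F)$. By the definition of $p_!$, it is also the
direct limit of the groups $H^j_C(p^{-1}(O);\mathcal F)$, where $O$ is an open
neighborhood of $v$ and $C$ is closed in $p^{-1}(O)$ and proper over $O$.
\item \emph{Poincar\'e duality.} If $Y$ is an $m$-manifold and $C$ is closed in
$Y$, then $H^q_C(Y)\cong H^{m-q}_c(C)^*$, compatibly with restriction to open
sets. The functional attached to $\beta$ is the induced map
$H_c^{m-q}(C)\to H^m_c(Y)$ followed by integration.
\end{itemize}

\begin{lema}\label{duality}
Let $g\in\Omega$ and $\beta\in H^q_{U_g}(P)$.
\begin{enumerate}
\item The class $\beta$ restricts to zero on $P\setminus|\beta|$. So every
chain $c$ with $\beta(c)=1$ meets $|\beta|$.
\item If $\ell_g\in|\beta|$, then for all $R,\eps>0$ there is an
$(R,\eps)$-chain $c$ for $g$ with $\beta(c)=1$.
\end{enumerate}
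\end{lema}

\begin{proof}
Write $U=U_g$, $U'=U'_g$ and $Y=\{b_g\neq\infty\}$. Let
$p=b_g\colon Y\to\R^m$ and $\cK=Rp_!\mathbf 1_Y$. The fibers of $p$ are stable
sets. By the definition of $q$, the cohomology sheaves of $\cK$ vanish in
degrees less than $q$.

Regard $\beta$ as a morphism $\mathbf 1_U\to\mathbf 1_Y[q]$. Since $p|_U$ is a
closed embedding, applying $Rp_!$ gives a morphism
$\beta'\colon\mathbf 1_{U'}\to\cK[q]$. The complex $\cK[q]$ has no cohomology
in negative degrees. Hence $\beta'$ is the same thing as a map of sheaves
$\mathbf 1_{U'}\to R^qp_!\mathbf 1_Y$, that is, a section $s$ of
$R^qp_!\mathbf 1_Y$ supported in $U'$. The same holds over each open set
$O\subset\R^m$. We claim that
\[
s|_O=0\quad\Longleftrightarrow\quad\beta|_{p^{-1}(O)}=0 .
\]
The implication from right to left is clear. If $s|_O=0$, then $\beta'|_O=0$.
Applying $H^{m-q}_c(O;\cdot)$, we see that the map
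\[
H_c^{m-q}(U\cap p^{-1}(O))\to H^m_c(p^{-1}(O))
\]
induced by $\beta$ is zero. Poincar\'e duality proves the claim.

By excision, whether $\beta$ vanishes on an open set $V\subset P$ depends only
on $V\cap U$. Every such intersection has the form $U\cap p^{-1}(O)$. So
$p(|\beta|)$ is the support of $s$. A section vanishes outside its support, and
(1) follows.

For (2) we may decrease $\eps$ so that $R\eps<1$. Then $C=C_g(R,\eps)$ is
proper over $B_\eps$. Suppose that there is no chain as in (2). Then the image
of $\beta$ in $H^q_C(Y_g(\eps))$ is zero. This means that the composition
$\mathbf 1_C\to\mathbf 1_U\to\mathbf 1_Y[q]$ is zero on $Y_g(\eps)$. Apply
$Rp_!$ and take stalks at $0$ in degree zero. We find that the composition
\[
H^0(C\cap S_g)\to H^0(\{\ell_g\})\to(R^qp_!\mathbf 1_Y)_0
\]
is zero. It sends the constant function $1$ to the germ of $s$ at $0$. So $s$
vanishes near $0$, and $\ell_g\notin|\beta|$.
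\end{proof}

In general a limit of cycles can vanish by cancellation. The chains we have
just found prevent this. Fix a nonprincipal ultrafilter $\omega$ on the
positive integers.

\begin{lema}\label{limit}
Let $g_i\to g$ in $\Omega$, $R_i\to\infty$ and $0\leq\delta_i\to0$. Put
$Y_i=Y_{g_i}(R_i)$ and $C_i=C_{g_i}(\delta_i,R_i)$, and let
$\beta_i\in H^q_{C_i}(Y_i)$. Then the formula
$\beta(c)=\lim_\omega\beta_i(c)$, for chains in $\{b_g\neq\infty\}$, defines a
class $\beta\in H^q_{U_g}(P)$.

Suppose also that, for every $\eps>0$ and all large $i$, the class $\beta_i$
takes the value $1$ on some $(1/4,\eps)$-chain for $g_i$. Then
$\ell_g\in|\beta|$.
\end{lema}

\begin{proof}
Let $Y=\{b_g\neq\infty\}$. A compact subset of $Y$ lies in $Y_i$ for large $i$.
If it misses $U_g$, then it misses $C_i$ for large $i$. So $\beta(c)$ is
defined for every chain $c$ in $Y$ whose boundary misses $U_g$. It is linear in
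$c$, and it vanishes on boundaries and on chains missing $U_g$. Hence $\beta$
belongs to $H^q_{U_g}(Y)$, which equals $H^q_{U_g}(P)$ by excision.

Fix $\eps<1/4$ and let $c_i$ be chains as in the hypothesis. For large $i$ the
pair $(c_i,\partial c_i)$ lies in the compact pair
\[
K=\{|a_g|\leq3/5,\ |b_g|\leq2\eps\},\qquad L=K\cap\{|a_g|\geq1/5\}.
\]
In the chart $\kappa_g$ choose a pair of finite polyhedra
$(K_1,L_1)\supset(K,L)$ with $K_1\subset Q_g\cap Y_g(3\eps)$ and
$L_1\cap U_g=\emptyset$. The group $H_q(K_1,L_1)$ is finite. So there is a
relative cycle $c$ of $(K_1,L_1)$ homologous to $c_i$ for $\omega$-almost every
$i$. For large $i$ we have $K_1\subset Y_i$ and $L_1\cap C_i=\emptyset$.
Therefore $\beta(c)=1$.

By Lemma \ref{duality}(1), $|\beta|$ contains a leaf with $a_g=0$ and
$|b_g|<3\eps$. Since $\eps$ is arbitrary and $|\beta|$ is closed,
$\ell_g\in|\beta|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
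Choose $g_0\in\Omega$ with $H^q_c(S_{g_0})\neq0$. By base change, this group is
the direct limit of the groups
\[
H^q_{C_{g_0}(R,\eps)}(Y_{g_0}(\eps)),\qquad R\eps<1,
\]
as $R$ increases and $\eps$ decreases. Indeed, $a_{g_0}$ is bounded on any
closed set that is proper over a neighborhood of $0$, once that neighborhood is
made smaller. So for some $(R_0,\eps_0)$ there is a class $\alpha$ whose image
is nonzero at every later stage. Thus, for every $R\geq R_0$ and every small
enough $\eps$, the class $\alpha$ takes the value $1$ on some $(R,\eps)$-chain
for $g_0$.

Choose $t_i\to+\infty$ and $\gamma_i\in\Gamma$ such that
$g_i=\gamma_ig_0h_{t_i}$ converges to some $g\in\Omega$. Let $\beta_i$ be the
translate of $\alpha$ by $\gamma_i$. By \eqref{scaling}, all the hypotheses of
Lemma \ref{limit} hold with $R_i=e^{t_i}\eps_0$ and $\delta_i=e^{-t_i}R_0$. We
obtain $\beta\in H^q_{U_g}(P)$ with $\ell_g\in|\beta|$.

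By Poincar\'e duality $H_c^{m-q}(U_g)\neq0$, so $q^u\leq m-q^s$. If $q=0$, then
$H^0(P,P\setminus U_g)\neq0$, and $U_g=P$ because $P$ is connected. All leaves
would then start at the same point of $S^m$. This point would be fixed by the
cocompact group $\Gamma$, which is impossible.
\end{proof}

\section{Recurrence of unstable cycles}\label{recurrence}

In the coordinate $b_g$ the flow acts on an unstable cycle by magnification. We
look for a cycle all of whose small pieces come back near a given position in
bounded time. For this we take a minimal family of magnifications, in the
spirit of Furstenberg's galleries (\cite{Fu}).

Give the set of closed subsets of $\R^m$ the Chabauty topology, which is
compact and metrizable. Convergence $F_i\to F$ means that every point of $F$ is
a limit of points $v_i\in F_i$, and that every accumulation point of a sequence
$v_i\in F_i$ lies in $F$. Let $\cG$ be the set of pairs $(g,F)$ such that
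\[
g\in\Omega,\qquad 0\in F,\qquad F=b_g(|\beta|)\ \text{ for some }
\beta\in H^q_{U_g}(P).
\]
It is nonempty by Proposition \ref{existence}. It is invariant under the action
$\gamma(g,F)=(\gamma g,F)$ of $\Gamma$, and under the \emph{zooms}
\[
Z_{v,t}(g,F)=(gn_vh_t,\ e^t(F-v)),\qquad v\in F,\quad t\geq0.
\]

\begin{lema}\label{compact}
The space $\Gamma\backslash\cG$ is compact.
\end{lema}

\begin{proof}
It is enough to show that $\cG$ is closed. Let $(g_i,F_i)\to(g,F)$, where
$F_i=b_{g_i}(|\beta_i|)$. Let $\beta$ be the limit given by Lemma \ref{limit},
with $R_i=i$ and $\delta_i=0$. We show that $F=b_g(|\beta|)$.

If $v\notin F$, there is a ball $O$ around $v$ that misses $F_i$ for large $i$.
Any chain in $b_g^{-1}(O)$ then misses $|\beta_i|$ for large $i$. By Lemma
\ref{duality}(1), $\beta$ vanishes on $b_g^{-1}(O)$. So
$v\notin b_g(|\beta|)$.

If $v\in F$, take $v_i\in F_i$ converging to $v$. Apply Lemma \ref{limit} to
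the same classes and to the sequence $g_in_{v_i}\to gn_v$. The limit class is
again $\beta$, and Lemma \ref{duality}(2) provides the required chains. Hence
$\ell_{gn_v}\in|\beta|$, that is, $v\in b_g(|\beta|)$.
\end{proof}

By Zorn's lemma there is a minimal nonempty closed subset $\cG_0\subset\cG$
invariant under $\Gamma$ and under zooms.

\begin{lema}\label{return}
Let $(z,F)\in\cG_0$ and let $\cO$ be an open neighborhood of $z$ in $G$. There
is a finite set $\cT\subset[0,\infty)$ with the following property. For every
$(g,F')\in\cG_0$ there are $v\in F'\cap B_1$ and $\tau\in\cT$ such that
$gn_vh_\tau\in\Gamma\cO$.
\end{lema}

\begin{proof}
Given $(g,F')\in\cG_0$, let $\mathcal A$ be the set of limits of sequences
$\gamma_iZ_{v_i,t_i}(g,F')$ with $\gamma_i\in\Gamma$, $v_i\in F'$, $v_i\to0$
and $t_i\to\infty$. It is a nonempty closed $\Gamma$-invariant subset of
$\cG_0$.

It is also invariant under zooms. Indeed, let $(g'',F'')$ be such a limit and
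let $w\in F''$. There are points $w_i\in e^{t_i}(F'-v_i)$ converging to $w$,
and by \eqref{scaling}
\[
Z_{w_i,t}\circ Z_{v_i,t_i}=Z_{v_i+e^{-t_i}w_i,\ t_i+t}.
\]
So $Z_{w,t}(g'',F'')\in\mathcal A$.

By minimality $(z,F)\in\mathcal A$. Hence there is $\tau\geq0$ such that
$gn_vh_\tau\in\Gamma\cO$ for some $v\in F'\cap B_1$. For fixed $\tau$ this is
an open and $\Gamma$-invariant condition on $(g,F')$. By Lemma \ref{compact},
finitely many values of $\tau$ suffice.
\end{proof}

\section{Size of unstable cycles}\label{size}

Throughout this section we fix $(z,F)\in\cG_0$ and an unstable cycle
$\beta_0\in H^q_{U_z}(P)$ with $F=b_z(|\beta_0|)$.

\subsection{Intersections at small scales}

Let $A=\{y\in\R^m:1/4\leq|y|\leq1/2\}$. By Lemma \ref{chart}(3), the compact
set $S'_z\cap A$ misses $U'_z$. Choose a finite polyhedron
$N\subset B_{3/4}\setminus U'_z$ containing $S'_z\cap A$ in its interior.
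Choose $\eta\in(0,1/8)$ smaller than $\dist(N,U'_z)$. By upper semicontinuity,
$z$ has an open neighborhood $\cO$ in $G$ such that
\begin{equation}\label{angles}
S'_g\cap A\subset\interior N\quad\text{and}\quad\dist(N,U'_g)>\eta
\qquad\text{for all } g\in\Omega\cap\Gamma\cO .
\end{equation}
This is our form of the big angles property of \cite[Lemma 3.3]{ABP}.

The holonomy of the foliation is only continuous. Nevertheless, two charts can
be compared at scale $r$ if their centers are much closer than $r$.

\begin{lema}\label{compare}
There are $\theta\in(0,1)$, $r_0\in(0,\rho_0)$ and a neighborhood $\cV$ of the
identity in $G$ with the following property. Let $r\leq r_0$, and let
$g,g'\in\Omega$ satisfy
\begin{equation}\label{close}
(g')^{-1}g\in\cV,\qquad\dist(gx_0,g'x_0)\leq\theta r .
\end{equation}
Then $\psi(y)=r^{-1}\kappa_{g'}(\sigma_g(ry))$ is defined for all $y\in B_1$,
and $|\psi(y)-y|<\eta$.
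\end{lema}

\begin{proof}
Let $\theta$ and $r$ tend to $0$ and let $\cV$ shrink to the identity. The
estimates below are uniform in $g$, $g'$ and $y$. The isometry $(g')^{-1}g$
tends to the identity in the $C^1$ sense near $x_0$, and it moves $x_0$ by
$o(r)$. So the point
\[
x=(g')^{-1}g\bigl(ry,\sqrt{1-r^2|y|^2}\bigr)
\]
equals $x_0+(ry,0)+o(r)$. In particular it is at distance $o(r)$ from $\Sigma$.

The geodesic $(g')^{-1}\sigma_g(ry)$ passes through $x$ and is tangent to the
pullback of $X$ by $g'$. This field points vertically upward at $x_0$. Since
$X$ is uniformly continuous, its direction at $x$ tends to the upward vertical.
So the geodesic crosses $\Sigma$ outward at distance $o(r)$ from $x$. Thus
$\psi(y)=y+o(1)$.
\end{proof}

Let $T$ be so large that $r=e^{-T}\leq r_0$. A \emph{$T$-return} is a pair
$(g,\beta)$ with
\[
g\in\Omega,\quad\beta\in H^q_{U_g}(P),\quad\ell_g\in|\beta|,\quad
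gh_{-T}\in\Gamma\cO,\quad gh_T\in\Gamma\cO .
\]
By \eqref{scaling} we have $S'_g=rS'_{gh_{-T}}$ and $U'_g=rU'_{gh_T}$. So for a
$T$-return, \eqref{angles} gives big angles at scale $r$:
\begin{equation}\label{small}
(r^{-1}S'_g)\cap A\subset\interior N,\qquad\dist(N,r^{-1}U'_g)>\eta .
\end{equation}

We attach to $(g,\beta)$ a linking homomorphism on reduced homology,
\[
\lambda\colon\widetilde H_{q-1}(B_1\setminus r^{-1}U'_g)\to\Z_2,\qquad
\lambda(\partial e)=\beta(\sigma_g(re)),
\]
where $e$ is a $q$-chain in $B_1$. It is well defined because $q\geq1$, the
ball is acyclic, and $\sigma_g^{-1}(U_g)\cap B_r=U'_g\cap B_r$ by Lemma
\ref{chart}. The \emph{type} of $(g,\beta)$ is the homomorphism
$\widetilde H_{q-1}(N)\to\Z_2$ induced by $\lambda$. The possible types form a
finite set independent of $T$. Translating a $T$-return by an element of
$\Gamma$ does not change its type.

The next lemma is the central step. It says that two returns of the same type
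which are close at scale $e^{-T}$ stay together for the whole time interval.

\begin{lema}\label{key}
There is $D>0$, independent of $T$, with the following property. If $(g,\beta)$
and $(g',\beta')$ are $T$-returns of the same type satisfying \eqref{close},
then
\[
\dist(gh_tx_0,g'h_tx_0)\leq D\qquad\text{for all }|t|\leq T.
\]
\end{lema}

\begin{proof}
Let $\lambda$ and $\lambda'$ be the two linking homomorphisms. By Lemma
\ref{duality}(2), for each $\eps\leq r/2$ there is an $(r/4,\eps)$-chain $c$
for $g$ with $\beta(c)=1$. Put $e=r^{-1}\kappa_g(c)$. As $\eps\to0$, the
compact sets
\[
\{|a_g|\leq r/2,\ |b_g|\leq\eps\}\quad\text{and}\quad
\{r/4\leq|a_g|\leq r/2,\ |b_g|\leq\eps\}
\]
decrease to their intersections with $S_g$, where $\kappa_g=a_g$. By
\eqref{small} we can therefore fix $\eps$ so small that $e$ lies in $B_{3/4}$
and $\partial e$ lies in $N$. Since the types agree,
\[
\lambda'(\partial e)=\lambda(\partial e)=\beta(c)=1.
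\]

Let $\psi$ be the map of Lemma \ref{compare}. The chain $\psi(e)$ lies in
$B_{7/8}$, and $\sigma_{g'}(r\psi(e))=c$. The straight line homotopy from
$\partial e$ to $\psi(\partial e)$ stays in $B_1$. It misses $r^{-1}U'_{g'}$,
by \eqref{small} applied to $g'$. Hence
\[
\beta'(c)=\lambda'(\psi(\partial e))=\lambda'(\partial e)=1 .
\]
It follows that $c$ contains a leaf $\ell\in U_{g'}$. This leaf satisfies
\[
|a_g(\ell)|,\ |b_g(\ell)|\leq r/2,\qquad a_{g'}(\ell)=0,\qquad
|b_{g'}(\ell)|=|\kappa_{g'}(\ell)|\leq7r/8 .
\]

Let $|t|\leq T$. By \eqref{scaling}, the coordinates of $\ell$ with respect to
$gh_t$ and to $g'h_t$ have norm at most $7/8$. So $\ell$ crosses $gh_t\Sigma$
at a point $x(t)$ and $g'h_t\Sigma$ at a point $x'(t)$, and these lie within a
universal distance $D_0$ of $gh_tx_0$ and $g'h_tx_0$ respectively. Both points
move forward along $\ell$ as $t$ increases. Hence the signed distance along
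$\ell$ from $x(0)$ to $x(t)$ differs from $t$ by at most $2D_0$, and the same
holds for $x'$. Also $\dist(x(0),x'(0))\leq2D_0+1$. The lemma follows with
$D=8D_0+1$.
\end{proof}

\subsection{Counting returns}

\begin{proof}[Proof of Proposition \ref{measure}]
Choose an open neighborhood $\cO'$ of $z$ and numbers $s_0,\delta>0$ such that
$\cO'h_s\subset\cO$ for $0\leq s\leq s_0$, and $zn_v\in\cO'$ for
$|v|\leq2\delta$. Let $\cT$ be the finite set given by Lemma \ref{return} for
$\cO'$. Put $E=F\cap\overline{B_\delta}$. We shall prove that, for all small
$\rho$, every $3\rho$-separated set $E_0\subset E$ satisfies
\begin{equation}\label{packing}
\#E_0\leq C\rho^{-m/2}.
\end{equation}
Here and below, $C$ denotes constants independent of $\rho$ and $E_0$. Taking
$E_0$ maximal, we can then cover $E$ by $C\rho^{-m/2}$ balls of radius $3\rho$.
So $E$ has finite $m/2$-dimensional Hausdorff measure. Since M\"obius maps are
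bi-Lipschitz on $S^m$, the proposition follows with $\beta=\beta_0$ and
$V=Y_z(\delta)$.

\emph{Producing returns.} Write $\rho=e^{-t}<\delta$. For each $w\in E_0$ apply
Lemma \ref{return} to $Z_{w,t}(z,F)$. We obtain $v\in F$ and $\tau\in\cT$ with
\[
|v-w|<\rho,\qquad zn_vh_{t+\tau}\in\Gamma\cO'.
\]
Keep only the points corresponding to the most frequent value of $\tau$. They
form a $\rho$-separated set $E_1\subset F\cap B_{2\delta}$ with
$\#E_1\geq\#E_0/\#\cT$.

Put $T=(t+\tau)/2$ and $r=e^{-T}$. We have $r\leq r_0$ if $\rho$ is small. For
$v\in E_1$ and $s\in r\Z\cap[0,s_0]$ let
\[
g_{v,s}=zn_vh_{T+s}.
\]
Then $g_{v,s}h_{-T}\in\cO$ and $g_{v,s}h_T\in\Gamma\cO$, so
$(g_{v,s},\beta_0)$ is a $T$-return. There are at least $s_0r^{-1}\#E_1$
indices $(v,s)$.

\emph{Grouping them.} Fix a compact set of $G$ whose $\Gamma$-translates cover
$G$. Divide it into finitely many sets $W$ with $W^{-1}W\subset\cV$. Divide
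each $W$ into at most $Cr^{-n}$ parts, on each of which the point $gx_0$ ranges
over a set of diameter at most $\theta r$. Translate each $g_{v,s}$ into the
compact set, and record the part in which it falls and its type. This divides
the indices into at most $Cr^{-n}$ classes. If $(v,s)$ and $(v',s')$ are in the
same class, there is $\gamma\in\Gamma$ such that Lemma \ref{key} applies to
$g_{v,s}$ and $\gamma g_{v',s'}$.

\emph{Each class has bounded size.} Fix $(v,s)$. For $(v',s')$ in its class,
Lemma \ref{key} at times $-T$ and $T$ gives
\[
\dist(zn_vh_sx_0,\ \gamma zn_{v'}h_{s'}x_0)\leq D,
\]
\[
\dist(zn_vh_{2T+s}x_0,\ \gamma zn_{v'}h_{2T+s'}x_0)\leq D.
\]
The first inequality confines $\gamma$ to a finite set independent of $\rho$.
For each $\gamma$, the second confines the point $zn_{v'}h_{2T}x_0$ to a ball
of radius $D+s_0$. These points are uniformly separated. Indeed, for distinct
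$v',v''\in E_1$ the vector $w=e^{2T}(v''-v')$ has norm at least $1$, and
\[
\dist(zn_{v'}h_{2T}x_0,\ zn_{v''}h_{2T}x_0)=\dist(x_0,n_wx_0)
=2\operatorname{arcsinh}(|w|/2).
\]
So there are boundedly many possibilities for $v'$. Finally, given $\gamma$ and
$v'$, the inequality in \eqref{close} leaves at most three values of
$s'\in r\Z$.

We conclude that $s_0r^{-1}\#E_1\leq Cr^{-n}$. Hence
\[
\#E_1\leq Cr^{-m}=Ce^{m\tau/2}\rho^{-m/2}.
\]
Since $\cT$ is finite, \eqref{packing} follows.
\end{proof}

\subsection{Flat unstable sets}

We use the following consequence of Ratner's measure classification
(\cite{Ra}). It is a case of Mozes's theorem on epimorphic subgroups
(\cite{Mo}).

\medskip
\noindent\emph{Let $J\subset G$ be a closed connected subgroup isomorphic to
$PSL_2(\R)$, and let $H\subset J$ correspond to the upper triangular matrices.
Then every $H$-invariant Borel probability measure on $\Gamma\backslash G$ is
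$J$-invariant.}
\medskip

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $X$ by $-X$ exchanges $q^s$ and $q^u$. By Proposition
\ref{existence} we may assume from the start that $1\leq q\leq m/2$. Put
$u=m-q$, so that $m/2\leq u\leq m-1$. Let $E=F\cap\overline{B_\delta}$ be as in
the proof of Proposition \ref{measure}. Since $u\geq m/2$, it has finite
$u$-dimensional Hausdorff measure.

We claim that $E$ has topological dimension at least $u$. The restriction of
$\beta_0$ to $Y_z(\delta)$ is nonzero, because $0\in F$. By Poincar\'e duality
it gives a nonzero functional on the middle term of the exact sequence
\[
H^u_c((U'_z\setminus F)\cap B_\delta)\to H^u_c(U'_z\cap B_\delta)\to
H^u_c(F\cap B_\delta).
\]
By Lemma \ref{duality}(1), this functional vanishes on the image of the first
map. So $H^u_c(F\cap B_\delta)\neq0$, and the claim follows.

By Lemma \ref{tangent} in the Appendix there are a point $v\in E$ and a line
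$L\subset\R^m$ through the origin such that
\[
\dist(w,e^t(F-v))\to0\quad\text{as } t\to+\infty,\qquad\text{for all } w\in L.
\]
Choose $t_i\to+\infty$ and $\gamma_i\in\Gamma$ such that
$g_i=\gamma_izn_vh_{t_i}$ converges to some $g\in\Omega$. We have
$e^{t_i}(F-v)\subset U'_{g_i}$, so upper semicontinuity gives $L\subset U'_g$.
Therefore $gH\subset\Omega$, where
\[
H=\{n_wh_t:w\in L,\ t\in\R\}.
\]

Let $J$ be the subgroup generated by the maps $n_w$ and the translations by
$w$, for $w\in L$. It is isomorphic to $PSL_2(\R)$, and it acts on the
hyperbolic plane $L\times(0,\infty)$ as the group of orientation preserving
isometries. The subgroup $H$ is the stabilizer in $J$ of the boundary point
$0$, so it corresponds to the upper triangular matrices.

The closure of $\Gamma\backslash\Gamma gH$ is a compact $H$-invariant subset of
$\Gamma\backslash\Omega$. Since $H$ is solvable, this set carries an
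$H$-invariant probability measure. By the result quoted above, the support of
this measure is $J$-invariant. Hence $g_*J\subset\Omega$ for some $g_*\in G$.
Let $j\in J$ be the element that rotates $L\times(0,\infty)$ by a right angle
about $x_0$. Then $\ell_{g_*}$ and $\ell_{g_*j}$ are two different leaves
through $g_*x_0$. This contradiction proves the theorem.
\end{proof}

\begin{obs}
Constant curvature enters through \eqref{scaling}, where the flow acts on
stable and unstable sets by similarities with inverse ratios, and again in the
last step. Compactness of $M$ is used throughout. We make no claim about
variable negative curvature or about manifolds with cusps.
\end{obs}

\section{Appendix}

We prove the fact from geometric measure theory that was used above. The
argument is classical and goes back to Federer (\cite{Fe}).

\begin{lema}\label{tangent}
Let $1\leq u\leq m-1$ be an integer. Let $E\subset\R^m$ be a compact set with
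finite $u$-dimensional Hausdorff measure and topological dimension at least
$u$. Then there are $v\in E$ and a linear subspace $L$ of dimension $u$ such
that $\dist(v+sw,E)=o(s)$ as $s\to0^+$, for every $w\in L$.
\end{lema}

\begin{proof}
Suppose that $E$ is purely $u$-unrectifiable. By the Besicovitch--Federer
projection theorem (\cite[Theorem 18.1]{Ma}), its orthogonal projection to
almost every $u$-plane has measure zero. So we can choose orthonormal
coordinates in which all the coordinate projections $\pi\colon\R^m\to\R^u$ send
$E$ to null sets. Each set $\Q^u-\pi(E)$ is then null. Hence, for almost every
$y\in\R^m$, no point of $E+y$ has $u$ rational coordinates. But the set of
points of $\R^m$ with at most $u-1$ rational coordinates has topological
dimension at most $u-1$ (\cite[Chapter III]{HW}). This contradicts the
hypothesis.

Therefore $E$ meets some $C^1$ submanifold of dimension $u$ in a set of
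positive $u$-dimensional measure (\cite[Chapter 15]{Ma}). Let $v\in E$ be a
Lebesgue density point of this set in the submanifold, and let $L$ be the
tangent space at $v$. For $w\in L$, the submanifold contains a point at
distance $o(s)$ from $v+sw$. By density, that point is at distance $o(s)$ from
$E$.
\end{proof}

\end{document}
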